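\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Exp}{{\mathbb E}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rk}{rk}
\newcommand{\HH}{{\operatorname{H}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
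\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random $j$-invariants and Selmer coranks in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any power $q$ of $2$. Let $j$ range over the elements of $\F_q(t)$ whose zeros are simple and finite, ordered by height. We prove that $50\%$ of the elliptic curves $y^2+xy=x^3+1/j$ have $2^\infty$-Selmer corank $0$, and $50\%$ have corank $1$. In particular, $100\%$ have rank at most $1$. The curves have pairwise distinct $j$-invariants, and no limit in $q$ is taken.

The proof embeds the Selmer group in the kernel of a $2$-adic matrix. Modulo any power of $2$, this matrix is a polynomial of bounded degree in the primes of multiplicative reduction and in the solutions of Artin--Schreier equations modulo those primes. We show that the solutions are uncorrelated with polynomials, and use them to move the matrix off the locus of corank at least $2$.
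\end{abstract}

\maketitle

\section{Introduction}

\subsection{Selmer coranks}

The model of B.~Poonen and E.~Rains leads to the prediction that half of the elliptic curves over a fixed global field have rank $0$ and half have rank $1$ \cite[Conjecture~1.2]{PR}. Work toward this prediction includes the following.
\begin{itemize}
\item M.~Bhargava and A.~Shankar \cite{BS} computed the average size of $\Sel_n$ over $\mathbb Q$ for $n\le5$. For other global fields see A.~J.~de~Jong \cite{dJ}, N.~Achenjang \cite{Ach}, and Bhargava, Shankar, and X.~Wang \cite{BSW}. Finitely many averages bound the proportion of curves of rank $\ge2$, but cannot show that it is $0$.
\item Over $\F_q(t)$, T.~Feng, A.~Landesman, and Rains \cite{FLR} found the distribution of Selmer groups when $q\to\infty$ before the height. For quadratic twists, J.~Ellenberg and Landesman \cite{EL} reversed the limits, and Landesman and I.~Levy \cite{LL} computed each moment for $q$ large in terms of that moment. For a fixed $q$ these methods also leave room for a positive proportion of curves of rank $\ge2$.
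\item A.~Smith \cite{Sm1,Sm2} proved that $50\%$ of the quadratic twists of any elliptic curve over $\mathbb Q$ have $2^\infty$-Selmer corank $0$ and $50\%$ have corank $1$. The corresponding statement for analytic ranks is announced in \cite{OAI}.
\end{itemize}
Smith's method relies on the congruences between twists of one curve. To our knowledge, the $50$--$50$ law has not been proved over a fixed global field for any algebraic family of elliptic curves with pairwise distinct $j$-invariants. We prove it for a family that contains a positive proportion of all $j$-invariants.

\subsection{Results for elliptic curves}

Fix a power $q$ of $2$, and let $k=\F_q(t)$. For $u\in k^\times$, the curve
\[
 E_u\colon y^2+xy=x^3+u
\]
has $j$-invariant $1/u$. Let $\mathcal U_N$ be the set of $u=f/g$, where $g\in\F_q[t]$ is monic and squarefree of degree $N$, and $f\in\F_q[t]$ is prime to $g$ and of degree at most $N$. Thus $j=1/u$ ranges over the rational functions of degree $N$ whose zeros are simple and different from $\infty$. Let $r(u)$ be the $\Z_2$-corank of $\Sel_{2^\infty}E_u$, defined by flat cohomology.

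\begin{theorem}\label{T:main}
For $u$ chosen uniformly from $\mathcal U_N$,
\[
 \lim_{N\to\infty}\Prob(r(u)=0)=\lim_{N\to\infty}\Prob(r(u)=1)=\frac12 .
\]
\end{theorem}

\begin{corollary}\label{C:main}
As $N\to\infty$, the curves $E_u$ with $u\in\mathcal U_N$ have the following properties.
\begin{enumerate}[\upshape (a)]
\item Asymptotically $100\%$ have rank at most $1$.
\item Half have root number $+1$. Of these, $100\%$ have rank $0$, finite $\Sha$, and $L(E_u,1)\ne0$, and satisfy the full Birch and Swinnerton-Dyer conjecture.
\item If the groups $\Sha(E_u)[2^\infty]$ are finite, then $50\%$ have rank $0$ and $50\%$ have rank $1$.
\end{enumerate}
\end{corollary}

\begin{remark}
This does not prove \cite[Conjecture~1.2]{PR} itself. We order by the height of $j$ instead of the height of a Weierstrass equation, we take one curve for each $j$, and we exclude multiple zeros of $j$. For root number $-1$ we obtain the Selmer corank but do not construct a point.
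\end{remark}

\subsection{The method}

Section~\ref{S:Selmer} constructs a square matrix $A(u)$ over $\Z_2$, indexed by bad places, whose corank is at least $r(u)$. We then vary $r$ prime factors $\pi_1,\dots,\pi_r$ of $f$. This changes the group scheme $E_u[2]$, and it changes $A(u)$ even modulo $2$. But the change has a simple form: $A=\sum_T8^{\#T}A_T$, where $T$ runs over the subsets of $\{1,\dots,r\}$, and $A_T$ is, to any fixed precision, a polynomial of bounded degree in the $\pi_i$ with $i\notin T$.

The leading digit of $A_{\{i\}}$ is computed by solving $z^2+z=H$ modulo $\pi_i$. Sections~\ref{S:AS} and~\ref{S:random} supply the estimates showing that this digit is uncorrelated with every polynomial of bounded degree in $\pi_i$. So we can hold all the polynomial data fixed while changing that digit in a prescribed way. The result is a cube of $2^r$ curves, and Section~\ref{S:matrices} shows that few of its vertices can have corank $\ge2$.

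Comparing Selmer groups at the vertices of a cube of primes is Smith's idea \cite{Sm1}. Our descent is a Witt vector version of the descents of K.~Kramer \cite{Kr}, J.~F.~Voloch \cite{Vo}, and D.~Ulmer \cite{Ul}. The digit above is a relative of R\'edei symbols and of the spins of \cite{FIMR}. We control it with the norms of W.~T.~Gowers \cite{Go}.

\subsection{Notation}

A \defi{prime} is a monic irreducible element of $\F_q[t]$. At a place $v$ we have $k_v\supset\calO_v\supset\mm_v$ and the residue field $\F_v$. The symbol $\Tr$ denotes the absolute trace, to $\F_2$ or $\Z_2$. For $z\in\F_2$ let $\psi(z)=(-1)^z$.

A map between abelian groups, or cosets of them, is \defi{polynomial of degree $\le d$} if its $(d+1)$-fold differences vanish. Compositions and biadditive pairings of polynomial maps are polynomial. The polynomial maps of degree $\le d$ from a group with $m$ generators to $\Z/2^\nu$ form a group with at most $(m+1)^d$ generators.

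\section{Families of $2$-adic matrices}\label{S:matrices}

Let $I$ be a finite set, and let $A$ be an $I\times I$ matrix over $\Z_2$. Let $n_{16}(A)$ be the number of its invariant factors that are divisible by $16$. Given an $I\times I$ matrix $J$ over $\F_2$, call $A$ \defi{$J$-singular} if there are $\mathbf v,\mathbf w\in\Z_2^I$ with $A\mathbf v=0$, $\mathbf w^tA=0$, and $\mathbf w^tJ\mathbf v\ne0$ in $\F_2$. For $\omega\in\{0,1\}^r$, write $\omega^T=\prod_{i\in T}\omega_i$ and $|\omega|=\sum\omega_i$.

\begin{proposition}\label{P:cube}
Given $m$ and $\epsilon>0$, there exist $\nu\ge4$ and $r$, independent of $I$, with the following property. Let $J$ have rank at most $2$. Let $A(\omega)$, for $\omega\in\{0,1\}^r$, be matrices such that $n_{16}(A(0))\le m$ and
\[
 A(\omega)\equiv\sum_T8^{\#T}\omega^TC_T\pmod{2^\nu},
\]
where the $C_T$ are integral and $C_{\{i\}}\equiv J\pmod2$ for all $i$. Then $A(\omega)$ is $J$-singular for at most $\epsilon2^r$ values of $\omega$.
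\end{proposition}

\begin{proof}
In Smith form, $A(0)$ consists of scalar blocks $1,2,4,8$ and a block of size at most $m$. In each scalar block, make the same change of basis on source and target, so that all but at most four basis vectors are killed by $J$ and do not occur in the image of $J$. We obtain a $2\times2$ block decomposition in which $A_{11}$ has size at most $m+16$, the matrix $J$ is supported in that block, $A_{12}(0)$ and $A_{21}(0)$ vanish, and $8A_{22}(0)^{-1}$ is integral.

Let $\mathfrak a$ be the $\Z_2$-span of the functions $2^{\#T}\omega^T$ with $T\ne\emptyset$. It is closed under multiplication. Modulo $2^\nu$ we have $A(\omega)=A(0)+8|\omega|\tilde J+8R(\omega)$, where $\tilde J$ lifts $J$ with the same support and $R$ has entries in $\mathfrak a$. Expanding a geometric series shows that the Schur complement $B=A_{11}-A_{12}A_{22}^{-1}A_{21}$ has the same form. So in $B$ the coefficient of $\omega_i$ is $8\tilde J$ modulo $16$, and that of $\omega^T$ is divisible by $2^{3+\#T}$ if $\#T\ge2$. These properties persist on every face of the cube. If $A(\omega)$ is $J$-singular, then so is $B(\omega)$.

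Given $n$, if $r$ is large enough, the cube is a disjoint union of $n$-dimensional faces on each of which $B\bmod2^\nu$ is a symmetric function. Indeed, suppose that on some large face the coefficient of $\omega^T$ depends only on $\#T$ when $\#T>s$. By Ramsey's theorem this holds also for $\#T=s$ on a large set of variables. It continues to hold for all $\#T\ge s$ when the other variables are given arbitrary values. Now descend from $s=\nu$.

On such a face, $B\equiv\sum_sB_s\binom ls$, where $l$ is the number of free variables equal to $1$. By Vandermonde's identity, $2^{s-1}\bigl(\binom{l'}s-\binom ls\bigr)\in(l'-l)\Z_2$. Hence
\[
 B(\omega')-B(\omega)\equiv8(l'-l)(\tilde J+2M)\pmod{2^\nu}
\]
for some integral $M$. Suppose that $B(\omega)$ and $B(\omega')$ are $J$-singular, with witnesses $(\mathbf v,\mathbf w)$ and $(\mathbf v',\mathbf w')$ that agree modulo $2$. Since $\mathbf w^t(B(\omega')-B(\omega))\mathbf v'=0$, we get $l\equiv l'\pmod{2^{\nu-3}}$. So at the $J$-singular vertices, $l$ lies in at most $4^{m+16}$ classes modulo $2^{\nu-3}$. For large $n$ their proportion is at most $4^{m+16}2^{4-\nu}$. Choose $\nu$, then $n$, then $r$.
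\end{proof}

Fix $I'\subseteq I$. Let $\Alt$ be the space of alternating matrices over $\F_2$ supported on $I'\times I'$. Call $A$ \defi{spread} if no nonzero vector in the left or right kernel of $A\bmod2$ vanishes on $I'$.

\begin{lemma}\label{L:tight}
Suppose that $A$ is spread.
\begin{enumerate}[\upshape (a)]
\item For uniform $J\in\Alt$, we have $\Prob(n_{16}(A+8J)>m)\le2^{1-m}$.
\item Let $J=\mathbf a\mathbf b^t+\mathbf b\mathbf a^t$ with $\mathbf a,\mathbf b\in\F_2^{I'}$ uniform. If $A$ has corank at least $2$, then $A$ is $J$-singular with probability at least $3/8$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}[\upshape (a)]
\item Let $K'$ and $K$ be the reductions modulo $2$ of the left and right kernels of $A\bmod8$. They have the same dimension $e$, and both inject into $\F_2^{I'}$. The pairing $\frac18\mathbf w^t(A+8J)\mathbf v$ on $K'\times K$ has nullity $n_{16}(A+8J)$. A given nonzero $\mathbf v\in K$ lies in its kernel with probability at most $2^{1-e}$, because $J\mathbf v$ is uniform in a hyperplane of $\F_2^{I'}$. So the expected number of nonzero kernel vectors is at most $2$.
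\item There are right and left kernel vectors $\mathbf v,\mathbf w$ with independent images in $\F_2^{I'}$. Then $\mathbf w^tJ\mathbf v$ is the determinant of a uniform $2\times2$ matrix over $\F_2$.\qedhere
\end{enumerate}
\end{proof}

\section{Artin--Schreier equations modulo primes}\label{S:AS}

For $\lambda\in\F_q((1/t))$, let $\fl\lambda$ be its polynomial part and $\res\lambda$ its coefficient of $1/t$. Identify $\Lambda:=t^{-1}\F_q[[1/t]]$ with the divisible $\F_q[t]$-module $\F_q((1/t))/\F_q[t]$. For squarefree $g$ and $z\in\F_q[t]/g$, put
\[
 \theta_g(z)=\sum_{g(\sigma)=0}\frac{z(\sigma)}{t-\sigma}=\frac{zg'\bmod g}{g}.
\]
Then $\Tr(bz)=\Tr\res(b\,\theta_g(z))$ for $b\in\F_q[t]$. The Cartier operator $C(a^2+tb^2)=b$ on $k$ satisfies $C\theta_g(z^2)=\theta_g(z)$.

For each prime $\pi$, let $G_\pi$ be an additive endomorphism of $\F_\pi$ such that $(G_\pi z)^2+G_\pi z=z$ whenever $\Tr z=0$. For $a,b\in\{1,2\}$, define an $\F_2$-bilinear form on $\Lambda$ by
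\[
 B_\pi^{a,b}(\lambda,\mu)=\Tr\left(\fl{\pi^b\mu}\cdot G_\pi\fl{\pi^a\lambda}\right),
\]
where the polynomial parts are reduced modulo $\pi$.

\begin{proposition}\label{P:rank}
Fix $D\ge5$. There is $c>0$ such that the following holds for all large $n$. Let $\mathcal C$ be a $D$-dimensional affine $\F_2$-subspace of $\F_q[t]$ consisting of primes of degree $n$.
\begin{enumerate}[\upshape (a)]
\item The form $\sum_{\pi\in\mathcal C}B_\pi^{a,b}(\lambda,\mu)$ has rank at least $cn$.
\item The form $\sum_{\pi\in\mathcal C}\bigl(B_\pi^{a,b}(\lambda,\mu)+B_\pi^{b,a}(\mu,\lambda)\bigr)$ has rank at most $2^{D+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose instead that the rank is $o(n)$ along a sequence. Write $\approx$ for equality of additive maps up to a map of rank $o(n)$. Let $M=\bigoplus_{\pi\in\mathcal C}\F_\pi$, with squaring map $F$ and $G=\bigoplus G_\pi$. Define $e\colon\Lambda\to M$ and $w\colon M\to\F_q[t]$ by
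\[
 e(\lambda)=(\fl{\pi^a\lambda})_\pi,\qquad w(z)=\sum_\pi\pi^b\theta_\pi(z_\pi).
\]
Our form is $\Tr\res(\mu\cdot wGe\lambda)$, so $wGe\approx0$. Also $et\approx te$, $wt\approx tw$, and $FG\approx G+1$, the errors having bounded rank.

We claim that $T_j:=wF^{-j}e\approx0$ for every $j\ge1$. Fix $R$. As functions of $(\lambda_1,\dots,\lambda_R)\in\Lambda^R$, define
\[
 Z_i=\sum_{l=1}^Rt^{l2^i}Ge\lambda_l,\qquad\mu_i=\sum_{l=1}^Rt^{l2^i}\lambda_l .
\]
Then $wZ_i\approx0$ and $FZ_i\approx Z_{i+1}+e\mu_{i+1}$. Therefore
\[
 \sum_{j=1}^{R-i}T_j\mu_{i+j}\approx wF^{i-R}Z_R\qquad(0\le i<R).
\]
The map $(\lambda_l)\mapsto(\mu_1,\dots,\mu_R)$ is onto $\Lambda^R$, since its determinant is nonzero. So the block triangular operator on the left has rank at most $\dim M+o(n)$. If $T_1,\dots,T_{j-1}\approx0$, its rank is at least $(R-j+1)\rk T_j-o(n)$. As $\dim M=O(n)$ and $R$ is arbitrary, the claim follows by induction.

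Put $\epsilon_\pi(\lambda)=\theta_\pi(\fl{\pi^a\lambda})$. Then $T_j=C^j\circ\sum_\pi\pi^{b2^j}\epsilon_\pi$. A polynomial $P$ vanishes if $C^j(t^iP)=0$ for $0\le i<2^j$. Since $\epsilon_\pi t\approx t\epsilon_\pi$, we deduce that $\sum_\pi\pi^{b2^j}\epsilon_\pi\approx0$ for every $j\ge1$. Write $\pi^b=\sum_lc_{\pi l}\beta_l$, where $c_{\pi l}\in\F_2$ and the $\beta_l$ form an $\F_2$-basis of the span of the $\pi^b$. The Moore matrix $(\beta_l^{2^j})$ is invertible, so $\sum_\pi c_{\pi l}\epsilon_\pi\approx0$ for each $l$. The summands have disjoint poles, so $\epsilon_\pi\approx0$ for every $\pi$. This is absurd, since $\lambda\mapsto\fl{\pi^a\lambda}$ maps onto $\F_\pi$.

(b) If $y,z\in\F_\pi$ have trace $0$, then $\Tr(yG_\pi z+zG_\pi y)=\Tr(yz)$. So, up to a form of rank at most $2$, the summand is $\Tr\res(\fl{\pi^a\lambda}\fl{\pi^b\mu}\pi'/\pi)$. Write each polynomial part as the whole series minus its fractional part. The term with two fractional parts has no residue, and in the other three the denominator $\pi$ cancels. So this is a polynomial of degree at most $4$ in $\pi$, and its sum over $\mathcal C$ vanishes.
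\end{proof}

\section{Selmer groups inside kernels of $2$-adic matrices}\label{S:Selmer}

\subsection{Descent with Witt vectors}

We use the Witt vectors $W$, with operators $F,V$ and Teichm\"uller map $[\;]$, and the de Rham--Witt forms $W\Omega^1$, filtered by $\Fil^n=V^nW\Omega^1+dV^nW$. We need the following standard facts \cite{Il,Ka}. On a smooth scheme, or a local field, $\dlog$ embeds $\calO^\times/2^n$ in $W_n\Omega^1$. There are residue maps $\Res_v\colon W\Omega^1_{k_v}\to W(\F_v)$ that commute with $V$, kill exact forms and regular forms, and send $b\dlog[a]$ to $\operatorname{ord}_v(a)\,b(v)$ for $b\in W(\calO_v)$. For a global form $\xi$, we have $\sum_v\Tr\Res_v\xi=0$.

For now let $u$ be an indeterminate, and let $E=E_u$. The Verschiebung $E_{u^2}\to E_u$ acts on $x$-coordinates by $x\mapsto x+u/x$. Let $\chi$ be the inverse limit of the kernels of the iterates $E_{u^{2^n}}\to E$. Over $\F_2[u^{\pm1}]$ there are exact sequences
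\begin{equation}\label{E:ST}
 0\to\chi^{-1}\otimes\mu_{2^n}\to E[2^n]\to\chi/2^n\to0 .
\end{equation}
By Tate's uniformization, the rank one $\Z_2$-sheaf $\chi$ extends over $u=0$ and is constant over $\F_2[[u]]$. The first three kernels have generators with $x$-coordinates $0$, $u$, and $u\zeta$, where $\zeta^2+\zeta=u^2$, and the second generator is a rational point. So Artin--Schreier--Witt theory identifies $\chi$ with the kernel of $\alpha F-1$ on $W\calO$, for a unit $\alpha\in W(\F_2[u])$ with
\begin{equation}\label{E:alpha}
 \alpha\equiv1+4[u]\pmod{V^3},\qquad\alpha(0)=1 .
\end{equation}
We scale the identification so that the Tate basis of $\chi$ has value $1$ at $u=0$. A local basis $\tau\in W\calO$ of $\chi$ turns the class of \eqref{E:ST} into an element $\mathfrak q\in\varprojlim\calO^\times/2^n$. The form $\kappa:=\tau^{-2}\dlog[\mathfrak q]$ is independent of $\tau$. Near $u=0$ we can take $\mathfrak q$ to be the Tate parameter, so $\kappa-\dlog[u]\in W\Omega^1_{\F_2[u]}$.

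Let $Y$ be a smooth affine $\F_2$-scheme, or the spectrum of a local field, mapping to $\operatorname{Spec}\F_2[u^{\pm1}]$. Consider a class in $\varprojlim\HH^1(Y,E[2^n])$. Its image in $\HH^1(Y,\chi)$ is the torsor of solutions $z$ of $(\alpha F-1)z=h$, for some $h\in W(\calO(Y))$. Locally, a solution $z$ and a basis $\tau$ lift the class to an element $a\in\varprojlim\calO^\times/2^n$. We fix signs so that replacing $z$ by $z+\tau$ divides $a$ by $\mathfrak q$. Then $\xi:=\tau^{-1}\dlog[a]+z\kappa$ descends to $Y$. We say that the \defi{pair} $(h,\xi)$ represents the class. It is well defined up to adding a \defi{gauge}
\[
 \bigl((\alpha F-1)z,\;z\kappa\bigr),\qquad z\in W(\calO(Y)).
\]
The construction is additive and functorial in $Y$. Since $\dlog$ is injective, only the zero class is represented by $(0,0)$.

\subsection{Local fields}

At a simple pole of $u$, the completion of $k$ has the form $K=\F((1/u))$ with $\F$ finite. Let $\calO\supset\mm$ be its valuation ring and maximal ideal.

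\begin{proposition}\label{P:local}
There is a $\Z_2$-linear map $P\mapsto(h_P,\xi_P)$ from $E(K)$ to $W(\F[u])\oplus W\Omega^1_K$ such that $(h_P,\xi_P)$ represents the Kummer class of $P$ and the following hold.
\begin{enumerate}[\upshape (a)]
\item The \defi{moments} $\Res([u]^m\xi_P)$, for odd $m\ge1$, define an isomorphism $E(K)\to\prod_mW(\F)$.
\item The form $\xi_P$ is regular modulo $\Fil^1$. If $a(P)\in\F$ is the reduction of the first moment, then
\[
 h_P\equiv4[a(P)]+8[a(P)u]\pmod{8W(\F)+V^4W(\F[u])}.
\]
\item For each $n$ there is $B$, independent of $\F$, with the following property. Modulo $V^n$, the vector $h_P$ is a sum of terms $V^j(c[u]^m)$ with $c\in W(\F)$ and $0\le m\le B$. Modulo $\Fil^n$ and regular forms, $\xi_P$ is a sum of terms $V^j(c[u]^m\dlog[u])$ and $dV^j(c[u]^m)$ with $0\le m\le B$. To these precisions, both depend only on the moments with $m\le B$.
\end{enumerate}
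\end{proposition}

\begin{proof}
Write $\wp(z)=z^2+z$. A nonzero point $P=(x,y)\in E(K)$ satisfies $\wp(y/x)=x+u/x^2$, which forces $x$ to have a pole of even order $2m\ge2$. So $E(K)$ has no $2$-torsion, and it is a pro-$2$ group since the reduction type is $\mathrm{II}^*$. Let $P_n\in E_{u^{2^n}}$ be successive preimages of $P$, with $x$-coordinates $x_n$. We can take $P_1$ and $P_2$ rational over $K$, with $x_1=x+O(u/x)$ and $x_2=x+O(1)$.

The Kummer class of $P$ modulo $2$ is the image of $x_1\in K^\times/2=\HH^1(K,\mu_2)$ \cite{Kr}. The other choice of $P_1$ gives $u/x_1$, of odd valuation. So $P\mapsto x_1$ embeds $E(K)/2$ in $\calO^\times/2$. For odd $m$ and $c\in\F^\times$ there is a point $P_{m,c}$ with $x=\wp(u^m/c)$, and its image is $1+cu^{-m}+\cdots$. Hence the embedding is onto, and the $P_{m,c}$, with $c$ in an $\F_2$-basis of $\F$, form a topological basis of $E(K)$.

Let $a=\Res(u\dlog x_1)$. If $m=1$, then $x=(u/a)^2+u/a+O(1)$. The two values of $x_3$ are $x_2\zeta$ with $\wp(\zeta)=u^4/x_2^2=a^4+O(u^{-2})$. So $P_3$ is defined over the constant extension with Artin--Schreier class $a$, and $\zeta=\zeta_0+O(u^{-2})$ with $\wp(\zeta_0)=a^4$. Over that extension the class of $P_4$ is $u^8/x_3^2$, the square of the other value of $x_3$. Up to a constant, this class equals
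\[
 \zeta_0\bigl((u/a)^2+u/a\bigr)\sim(\sqrt{\zeta_0}+\zeta_0)u/a=au .
\]
If $m>1$, the same conclusions hold with $a=0$. By \eqref{E:alpha}, a constant gauge divisible by $4$ changes $h$ modulo $V^4$ only by a constant. So each $P$ has a pair in which $h$ satisfies the congruence in (b) and $\xi\equiv\dlog x_1\pmod{\Fil^1}$.

It remains to make uniform choices. The complement $Y$ of $x=0$ in $E$ is affine. Represent the class of the tautological point over $Y$ by a pair that vanishes along the origin, and pull it back by $P_{m,c}$. The coordinates $1/x$ and $y/x^2$ of $P_{m,c}$ are $O(u^{-m})$. So at each finite level these pairs have poles of bounded order and tend to $0$ as $m\to\infty$, uniformly in $\F$. We have $W(K)=W(\F[u])\oplus W(\mm)$, and $F-1$ is bijective on $W(\mm)$. By \eqref{E:alpha} and successive approximation, a unique gauge with $z\in W(\mm)$ moves $h$ into $W(\F[u])$, and it preserves the two uniform properties. Now (b) holds for all $m$ beyond an absolute bound. For the remaining $m$ it holds if we first apply a gauge of bounded pole order.

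Extend by linearity and continuity. In our basis, the matrix of moments is block triangular modulo $2$, with invertible diagonal blocks. Modulo $2^n$, the $m$-th moment vanishes on $P_{m',c}$ once $m'$ exceeds a bound depending only on $m$ and $n$. So the matrix is invertible, and its inverse has the same boundedness property. This gives (a) and (c).
\end{proof}

\subsection{Global fields}

Let $u=f/g\in\mathcal U_N$. We write $s$ for poles of $u$, and $p$ for zeros, with multiplicities $m_p$; the place $\infty$ may be a zero. Fix a pole $s_0$. Assume that there is a finite zero $p_0$ of odd degree, and fix one. Let $I$ be the set of zeros and poles other than $p_0$ and $s_0$.

Since $\HH^1(\mathbb P^1,W\calO)=0$, each $b\in W(k_s)$ has a \defi{polar part} $b^\flat\in W(k)$, regular outside $s$, with $b^\flat-b\in W(\calO_s)$. We normalize it so that $b^\flat(p_0)$ has trace $0$ in $W(\F_q)$. The map $\flat$ is additive and commutes with $V$.

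For every place $v$, fix a $\Z_2$-linear endomorphism $G_v$ of $W(\F_v)$ with $(F-1)G_vz=z$ whenever $\Tr z=0$. Its reduction is as in Section~\ref{S:AS}. Extend $G_s$ to $W(\calO_s)=W(\F_s)\oplus W(\mm_s)$ by using $(F-1)^{-1}$ on the second summand.

Given $\mathbf c\in\Z_2^I$, put $c_{p_0}=c_{s_0}=0$. Take unknowns $(P_s,z_s)_s$ in
\[
 \mathcal X=\prod_sE(k_s)\times VW(\calO_s),
\]
and abbreviate
\[
 y_s=h_{P_s}+(\alpha-1)Fz_s,\qquad h=\sum_sy_s^\flat,\qquad\rho_p=c_p+m_pG_ph(p).
\]
We impose the equations
\begin{align}
 z_s&=2c_s+G_s(h-y_s),\label{E:z}\\
 \Tr\Res_s(b\,\xi_{P_s})&=-\sum_p\Tr\bigl(b^\flat(p)\rho_p\bigr)-\sum_{s'}\Tr\Res_{s'}\bigl(b^\flat z_{s'}\kappa+(b^\flat-\delta_{ss'}b)\xi_{P_{s'}}\bigr),\label{E:P}
\end{align}
the second for all $b=c[u]^m\in W(k_s)$ with $c\in W(\F_s)$ and odd $m\ge1$. By Proposition~\ref{P:local}(a), equation \eqref{E:P} is a formula for $P_s$. So the system reads $X=X_0(\mathbf c)+\mathcal LX$ for a linear operator $\mathcal L$ on $\mathcal X$.

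Filter $\mathcal X$ by $\mathcal X_n=\prod_s2^nE(k_s)\times V^{n+1}W(\calO_s)$. On $\mathcal X_n$, Proposition~\ref{P:local}(b) and \eqref{E:alpha} give
\begin{equation}\label{E:orders}
 y_s\equiv0\pmod{V^{n+2}},\qquad h\equiv0\pmod{V^{n+3}},
\end{equation}
and the last sum in \eqref{E:P} is divisible by $2^{n+1}$. Thus $\mathcal L\mathcal X_n\subseteq\mathcal X_{n+1}$, and the system has the unique solution $\sum_n\mathcal L^nX_0(\mathbf c)$. Using this solution, define an $I\times I$ matrix $A=A(u)$ over $\Z_2$ by
\[
 (A\mathbf c)_p=\tfrac18\Tr h(p),\qquad(A\mathbf c)_s=\tfrac14\Tr\,(h-y_s)(s).
\]

\begin{theorem}\label{T:matrix}
The corank of $A(u)$ is at least $r(u)$.
\end{theorem}

\begin{proof}
Represent a class in $\varprojlim\Sel_{2^n}E_u$ by a pair $(h,\xi)$ over the good locus. At a pole $s$ the pair is $(h_{P_s},\xi_{P_s})$ plus the gauge of some $z_s$. At a zero $p$ the curve is a Tate curve, so the pair is $(0,\tau^{-1}\dlog[a_p])$ plus the gauge of some $z_p$. After a global gauge, all the $z_v$ lie in $W(\calO_v)$. Then $h$ is regular at each $p$, with $h(p)=(F-1)z_p(p)$. The form $\xi$ has a logarithmic pole at $p$, whose residue $\rho_p$ satisfies $(F-1)\rho_p=m_ph(p)$. At a pole we have $h-y_s=(F-1)z_s$.

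As $\deg p_0$ is odd, a gauge in $W(\F_q)$ makes the trace of $h(p_0)$ in $W(\F_q)$ zero. Then $h=\sum y_s^\flat$. The elements $\rho_p-m_pG_ph(p)$ and $z_s-G_s(h-y_s)$ are killed by $F-1$, so they lie in $\Z_2$. The remaining gauge in $\Z_2$ makes the one at $s_0$ zero. After doubling the class, we may call these elements $c_p$ and $2c_s$. Then \eqref{E:z} holds. Equation \eqref{E:P} is the residue theorem for $b^\flat\xi$, in which $c_{p_0}$ drops out by the normalization of $\flat$. Traces vanish on the image of $F-1$, so $A\mathbf c=0$. The vector $\mathbf c$ is linear in the class. If $\mathbf c=0$, then all $P_s$ and $z_s$ vanish by uniqueness, so $(h,\xi)=(0,0)$.
\end{proof}

\subsection{Dependence on the zeros}

For a finite zero $p$ put $\eta_p=\dlog p+(\deg p)\dlog p_0\in\Omega^1_k$, and put $\eta_\infty=\dlog p_0$. For $v\in I$ define $e_v\in\F_q[t]/g=\prod_s\F_s$ as follows: $e_p=(\Res_su\eta_p)_s$, and $e_s$ is the idempotent at $s$. The residue theorem gives
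\begin{equation}\label{E:recip}
 \Tr\,(cu)^\flat(p)=\Tr(c\,e_{p,s})\qquad(c\in\F_s,\ p\in I).
\end{equation}
Let $H_v=\sum_s(e_{v,s}u)^\flat\in k$. This is $\theta_g(e_vf/g')$ plus a constant.

Now write $f=f_0\pi_1\cdots\pi_r$, where $p_0\mid f_0$. Fix $f_0$ and $g$, and let $\pi_i$ vary over primes of degree $n_i$, where the $n_i$ are distinct and no prime factor of $f_0g$ has degree $n_i$. We identify the index sets $I$ in the obvious way.

\begin{proposition}\label{P:expansion}\hfill
\begin{enumerate}[\upshape (a)]
\item Modulo $2$, we have $A_{sp}=A_{ps}=\Tr\Res_su\eta_p$ and $A_{ss'}=0$.
\item We have $A=\sum_{T\subseteq\{1,\dots,r\}}8^{\#T}A_T$ for integral matrices $A_T$, and
\[
 (A_{\{i\}})_{wv}\equiv\Tr\bigl(H_w(\pi_i)\cdot G_{\pi_i}H_v(\pi_i)\bigr)\pmod2 .
\]
\item Given $\nu$ and $r$, there is $d\ge4$, independent of $f_0$, $g$, and the $n_i$, such that $A_T\bmod2^\nu$ is given by a polynomial map of degree $\le d$ in $\pi_1,\dots,\pi_r$ and $(\Gamma_i)_{i\in T}$. Here $\Gamma_i$ is a function of $\pi_i$ alone, with values in a finite abelian group having $O_{q,\nu,r}(n_i^2)$ generators.
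\end{enumerate}
\end{proposition}

\begin{proof}
(a) Modulo $2$, equations \eqref{E:P} and \eqref{E:recip} give $a(P_s)=\sum_pc_pe_{p,s}$. Also $z_s\equiv2c_s\pmod{V^2}$. By Proposition~\ref{P:local}(b) and \eqref{E:alpha},
\begin{equation}\label{E:digit}
 h\equiv8\Bigl[\sum_s\bigl((a(P_s)+c_s)u\bigr)^\flat\Bigr]=8\Bigl[\sum_vc_vH_v\Bigr]\pmod{V^4},
\end{equation}
and $h-y_s\equiv4[a(P_s)]\pmod{V^3}$. Now use \eqref{E:recip} again.

(b) Write $\mathcal L=\mathcal L_0+\sum_i\mathcal L_i$, where $\mathcal L_i$ is the term of \eqref{E:P} containing $G_{\pi_i}$. By \eqref{E:orders}, $\mathcal L_i$ raises the filtration by $3$. Expand $\sum\mathcal L^n$ into words, and let $8^{\#T}A_T$ be the contribution of the words in which the $\mathcal L_i$ that occur with $i\ge1$ are exactly those with $i\in T$. Then $A_T$ is integral.

Only the word $\mathcal L_i$ contributes to $A_{\{i\}}$ modulo $2$. For the $v$-th column, \eqref{E:digit} shows that this word produces points $8P_s'$ with
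\[
 \Tr\bigl(c\,a(P_s')\bigr)=\Tr\bigl((cu)^\flat(\pi_i)\cdot G_{\pi_i}H_v(\pi_i)\bigr)\qquad(c\in\F_s).
\]
As in (a), the entry in row $w$ is $\sum_s\Tr(e_{w,s}a(P_s'))$. This is the stated value.

(c) Work at a fixed finite level, so that only boundedly many words matter. Use the moments as coordinates on $E(k_s)$; then $\mathcal X$ does not depend on the $\pi_i$. It suffices to show that $X_0$, the $\mathcal L_i$, and the output map are polynomial of bounded degree.

The Teichm\"uller map to $W_n$ is polynomial, because $F$ is injective and $F^{n-1}[\pi]$ is the $2^{n-1}$-th power of any lift of $\pi$. So $[u]$, $d[u]$, $\alpha$, and $\kappa-\dlog[u]$ are polynomial in the $\pi_i$. By Proposition~\ref{P:local}(c), only bounded nonnegative powers of $[u]$ occur anywhere; note that on the right of \eqref{E:P}, the form $\xi_P$ matters only modulo regular forms. Wherever $\dlog[u]$ occurs, it is multiplied either by a positive power of $[u]$, giving $[u]^{m-1}d[u]$, or by a regular function, whose value is then minus the residue. This handles everything but evaluation at $\pi=\pi_i$.

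The vectors evaluated at $\pi$ are sums of terms $V^j([\pi]b)^\flat$, with $b\in W(k_s)$ polynomial in the data; here we use $\alpha(0)=1$. Their traces are polynomial, because the residue theorem gives
\[
 \Tr\,([\pi]b)^\flat(\pi)=n_i\Tr\,([\pi]b)^\flat(\infty)-\Tr\Res_s(b\,d[\pi]).
\]
This handles $X_0$ and the output map. Finally, let $Q_i$ be the group of truncated Witt vectors over $\F_q[t]$ whose $j$-th component has degree at most $2^jn_i$ for all $j$. It has $O(n_i)$ generators. The vector $([\pi]b)^\flat-[\pi]b^\flat$ lies in $Q_i$, is polynomial in the data, and has the same value at $\pi$ as $([\pi]b)^\flat$. So $\mathcal L_i$ is polynomial in the primes and in the bilinear form $\Gamma_i(y,z)=\Tr(y(\pi)G_\pi z(\pi))$ on $Q_i$.
\end{proof}

\section{Random rational functions}\label{S:random}

\subsection{Shapes}

The \defi{shape} of $u=f/g$ is the list of degrees and multiplicities of the prime factors of $f$ and of $g$. Given the shape, the prime factors whose degree occurs only once are uniformly distributed, and independent of each other and of the rest of $u$. Call a place \defi{small} if its degree is at most $N^{1/10}$, and \defi{large} otherwise. A \defi{test prime} is one with degree in $[N^{1/5},N^{3/5}]$.

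Fix $\epsilon>0$ and integers $r,d\ge1$. Put $\beta_i=(5d)^{1-i}/200$.

\begin{lemma}\label{L:shape}
There exist $\delta>0$ and $b_0$ such that, for large $N$, the following hold with probability at least $1-\epsilon$.
\begin{enumerate}[\upshape (a)]
\item The product $fg$ has at most $3\log N$ prime factors, and at most $\frac14\log N$ small ones. Those of degree at least $\log N$ are simple and have distinct degrees.
\item Each of $f$ and $g$ is divisible by at least $\frac38\log N$ test primes.
\item The polynomial $f$ has prime factors $\pi_i$ of degrees $n_i\in[N^{\beta_i},N^{2\beta_i}]$ for $1\le i\le r$, and a prime factor $p_0$ of odd degree in $[\log N,N^{\beta_r})$.
\item For some $b$ with $2\le b\le b_0$, the largest prime factors $P_1,\dots,P_b$ of $f$ have degrees at least $N^{4/5}$, with sum at least $(1-\delta)N$. The largest prime factor $s_0$ of $g$ has degree greater than $3\delta N$.
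\end{enumerate}
\end{lemma}

\begin{proof}
Our pairs $(f,g)$ form a positive proportion of all pairs, so we may take $f$ and $g$ independent. For a random polynomial, the number of prime factors with degree in one of these ranges is concentrated near the sum of $1/n$ over the range, and the largest degrees follow the Poisson--Dirichlet law \cite{ABT}. The probability of a repeated degree beyond $\log N$ is $O(\sum_{n\ge\log N}n^{-2})$.
\end{proof}

From now on, condition on a shape with these properties, and choose $\pi_i$ and $p_0$ by a rule depending only on the shape. All estimates are uniform in the shape. Let $I'\subseteq I$ be the set of large places in $I$.

\begin{proposition}\label{P:spread}
With probability $1-o(1)$, the matrix $A(u)$ is spread.
\end{proposition}

\begin{proof}
There are at most $2^{1+\frac14\log N}$ vectors $\mathbf c\in\F_2^I$ supported on small places. We show that each nonzero one lies in the left or right kernel with probability $O(2^{-\frac38\log N})$. We use Proposition~\ref{P:expansion}(a). We also use the consequence of Weil's theorem that primes of degree $n$ are equidistributed among the invertible classes modulo any polynomial of degree $o(n)$, with relative error $O(q^{-n/3})$.

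Suppose that $c_p\ne0$ for some zero $p$. Then $\eta=\sum c_p\eta_p$ is nonzero, and for degree reasons it does not vanish at any test pole $s$. We need $\Tr\Res_su\eta=0$ for all of these. As $P_1$ varies, the residues are nearly uniform and independent in the groups $\F_s^\times$. This gives the bound.

Otherwise $\mathbf c$ is supported on poles, and we need $\sum_sc_s\Tr\Res_su\eta_p=0$ for every test zero $p$. Let $M$ be the product of the small poles. The test zeros are nearly uniform and independent modulo $M^2$. Their classes modulo $M$ determine the residues of $u\,dt$ at the small poles. Given these classes, the derivatives $p'$ are still nearly uniform and independent modulo $M$. So the conditions are nearly independent, each with probability $1/2$.
\end{proof}

\subsection{Polar parts}

Write $f=f_0\Pi$ with $\Pi=\pi_1\cdots\pi_r$, and let $\gamma=f_0/g'\in\F_q[t]/g$. For poles $s\ne s_0$ and primes $p\mid f_0$, define elements of $\Lambda$ by
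\[
 \lambda_s=\theta_g(\gamma e_s),\qquad\lambda_p=\theta_g(\gamma^2p'/p),\qquad\lambda_*=\theta_g(\gamma^2).
\]
They do not involve the $\pi_i$. Since $\theta_g(Rz)=R\theta_g(z)-\fl{R\theta_g(z)}$ for $R\in\F_q[t]$, we have, modulo each $\pi_i$,
\begin{equation}\label{E:ends}
 H_s\equiv\fl{\Pi\lambda_s}+\text{const},\qquad H_p\equiv\fl{\Pi^2(\lambda_p+(\deg p)\lambda_{p_0})}+\text{const}.
\end{equation}
The second formula holds also for $p=\infty$, with $\lambda_p=0$, and for $p=\pi_j$, with $\lambda_p=\lambda_*\pi_j'/\pi_j$. The constants lie in $\F_q$ and are polynomial of degree at most $2$ in each $\pi_i$. For $v\in I'$, the series $\lambda_v$ occurs only in $H_v$.

Let $n=\lceil N^{1/50}\rceil$, and let $\boldsymbol\lambda$ be the list of the first $n$ coefficients of $\lambda_*$, the $\lambda_s$, and the $\lambda_p$ with $p\mid f_0$. Since $n\ge2\deg\Pi$, the polynomial parts in \eqref{E:ends} depend on $(f_0,g)$ only through $\boldsymbol\lambda$.

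\begin{proposition}\label{P:lambda}
Up to $o(1)$ in total variation, the components of $\boldsymbol\lambda$ indexed by $I'$ are uniform, and independent of each other and of the remaining components.
\end{proposition}

Put $\ell=N^{1/20}$. Call $\theta\in\Lambda$ \defi{$M$-close} if $R\theta=O(t^{-M+O(\ell)})$ in $\Lambda$ for some nonzero polynomial $R$ of degree $O(\ell)$.

\begin{lemma}\label{L:Hankel}
Let $\Delta_j$ be boundedly many independent uniform polynomials of degrees less than $m_j$, where $m_j\ge N^{1/2}$. If $|\Exp\,\psi(\Tr\res(\theta\prod\Delta_j))|\ge q^{-O(\ell)}$, then $\theta$ is $(\sum m_j)$-close.
\end{lemma}

\begin{proof}
Averaging over $\Delta_1$ shows that $\theta\prod_{j>1}\Delta_j$ is $m_1$-close with probability at least $q^{-O(\ell)}$. So it suffices to prove the following for $M,m\ge N^{1/2}$: if $\theta\Delta$ is $M$-close for a proportion $q^{-O(\ell)}$ of the $\Delta$ of degree less than $m$, then $\theta$ is $(M+m)$-close.

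We may assume that the same $R$ works for all these $\Delta$. After decreasing $M$ by $O(\ell)$, the linear map taking $\Delta$ to the first $M$ coefficients of $R\theta\Delta$ has rank $\rho=O(\ell)$. Take $R_1\ne0$ of degree at most $\rho$ in its kernel. If $R_1R\theta\ne0$, let its leading term have degree $-M'-1$, so $M'\ge M$. The polynomials $t^iR_1$ with $M'-M<i\le\min(M',m-\rho-1)$ have independent images. Hence $M'\ge M+m-2\rho-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lambda}]
A character of $\boldsymbol\lambda$ is given by polynomials $y_*,y_s,y_p$ of degree less than $n$. Its value is $\psi(\Phi)$, where
\[
 \Phi=\Tr\Bigl(\gamma^2\bigl(Y^2+y_*+\sum_{p\mid f_0}y_pp'/p\bigr)\Bigr).
\]
Here $Y\equiv y_s\pmod s$ for $s\ne s_0$ and $Y\equiv0\pmod{s_0}$, and traces are from $\F_q[t]/g$. There are $q^{O(n\log N)}=o(q^\ell)$ characters. So it suffices to show that $|\Exp\,\psi(\Phi)|\ge q^{-\ell}$ implies $y_v=0$ for all $v\in I'$.

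Write $f_0=f_1P_1\cdots P_b$, so $\deg f_1\le\delta N$. Choose a test pole $\varpi$, and fix everything except $\varpi$ and the $P_j$ in such a way that the mean is still at least $q^{-\ell}$ in absolute value. Then, for a proportion $q^{-O(\ell)}$ of the $\varpi$, the mean over the $P_j$ is at least $q^{-O(\ell)}$ in absolute value. By Cauchy--Schwarz this remains true after we difference $\Phi$ boundedly many times along subspaces. Differencing in every $P_j$ also removes the conditions that they be prime, since $b\ge2$.

We will repeatedly use the following observation. Suppose that $R\theta_g(U)=O(t^{-(1-\delta)N+o(N)})$ in $\Lambda$, with $R\ne0$ of degree $o(N)$. Then
\begin{equation}\label{E:square}
 R^2(Ug')^2\equiv Q^2\pmod g,\qquad\deg Q\le\delta N+o(N).
\end{equation}
This is impossible if $(Ug')^2$ is represented by a nonsquare polynomial of degree at most $2\delta N+o(N)$, because the congruence would be an equality.

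\emph{Step 1: every $y_{P_i}$ is a square.} Difference twice in $P_i$, in directions $S_1^2$ and $tS_2^2$, and once in each other $P_j$, in direction $\Delta_j$. Only the term containing $P_iP_i'$ survives, and it becomes $\Tr(US_1S_2\prod_{j\ne i}\Delta_j)$ with $(Ug')^2=y_{P_i}f_1^2$. By Lemma~\ref{L:Hankel} and the observation, $y_{P_i}=z_i^2$ for a polynomial $z_i$.

\emph{Step 2: the $z_i$ are equal.} If $P_i=a_1^2+ta_2^2$, then $P_iP_i'=(a_1a_2)^2+tP_i'^2$. The first summand contributes $\Tr\res(z_if_1a_1a_2\prod_{j\ne i}P_j/g)$ to $\Phi$. Difference once in each $P_j$, with $\deg\Delta_j<\deg P_j-n-2$. This kills that residue for degree reasons, and leaves
\begin{equation}\label{E:multilinear}
 \Tr\Bigl(U_0\prod_j\Delta_j+\sum_iU_i\Delta_i'\prod_{j\ne i}\Delta_j\Bigr),
\end{equation}
where
\[
 (U_0g')^2=f_1^2\Bigl(Y^2+y_*+\sum_{p\mid f_1}y_pp'/p\Bigr),\qquad(U_ig')^2=tz_i^2f_1^2 .
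\]
For a proportion $q^{-O(\ell)}$ of the values of the other variables, \eqref{E:multilinear} is a bilinear form $\beta(\Delta_i,\Delta_j)$ of rank $O(\ell)$. Then $\beta(t\Delta_i,\Delta_j)-\beta(\Delta_i,t\Delta_j)=\Tr((U_i+U_j)\prod_l\Delta_l)$ also has rank $O(\ell)$. Lemma~\ref{L:Hankel} and the observation give $z_i=z_j$.

\emph{Step 3: the $z_i$ vanish.} Now \eqref{E:multilinear} equals $\Tr\res(\theta\prod\Delta_j)$ with $\theta=\theta_g(U_0)+\theta_g(U_1)'$. So $\theta$ is $(1-\delta)N$-close, for a proportion $q^{-O(\ell)}$ of the $\varpi$. The elements $\theta_i=\varpi\theta_g(U_i)\in\Lambda$ do not depend on $\varpi$, since $g'\equiv\varpi(g/\varpi)'\pmod{g/\varpi}$. We have $\varpi^2\theta=\Psi(\varpi)$, where $\Psi(S)=S\theta_0+(S\theta_1)'$ is linear in $S$. Hence, for some $R\ne0$ of degree $O(\ell)$, the bound $R\Psi(S)=O(t^{-(1-\delta)N+o(N)})$ holds on a subspace of codimension $O(\ell)$ in the polynomials of degree at most $\deg\varpi$. This subspace contains $S$ and $tS$ for some $S\ne0$ of degree $O(\ell)$. As $\Psi(tS)-t\Psi(S)=S\varpi\theta_g(U_1)$, the observation gives $z_1=0$.

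\emph{Step 4.} Now $\theta_g(U_0)$ is $(1-\delta)N$-close, so \eqref{E:square} holds for $U_0$ with $\deg R=O(\ell)$. Reduce it modulo $s_0$, where $Y=0$. Since $\deg s_0>3\delta N$, we obtain the identity
\[
 y_*+\sum_{p\mid f_1}y_pp'/p=(Q/Rf_1)^2 .
\]
A square has no simple poles, so $p\mid y_p$. Thus $y_p=0$ for large $p$. Substituting the identity into \eqref{E:square} gives $s\mid Rf_1y_s$ for each $s\ne s_0$. Thus $y_s=0$ for large $s$.
\end{proof}

\section{The distribution of the corank}

\subsection{Independence from polynomials}

Let $\epsilon>0$. Choose $m$ with $2^{1-m}\le\epsilon$. Choose $\nu$ and $r$ by Proposition~\ref{P:cube}, and $d$ by Proposition~\ref{P:expansion}(c). Fix a shape as in Lemma~\ref{L:shape}. Below, $c$ denotes various positive constants depending only on $q$ and $\epsilon$.

Write $\bar A_i$ for $A_{\{i\}}\bmod2$. It is polynomial of degree $\le d$ in $(\pi_j)_{j>i}$. On tuples of primes, all such polynomials are determined by their values on a fixed set $\mathcal Y_i$ of $O(n_{i+1}^d)$ tuples of primes. Here $n_{r+1}=1$. Our choice of the $\beta_i$ gives
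\begin{equation}\label{E:scales}
 (\#I)^2n_{i+1}^{2d}=o(n_i).
\end{equation}

\begin{proposition}\label{P:Gowers}
With probability $1-o(1)$, the pair $(f_0,g)$ has the following property for every $i$. For all but a proportion $2^{-cn_i}$ of the tuples $(\pi_j)_{j\ne i}$,
\[
 \biggl|\Exp_{\pi_i}\,e^{2\pi\sqrt{-1}\,\phi(\pi_i)}\,\psi\Bigl(\sigma\bigl(\bar A_i(\pi_1,\dots,\pi_r)\bigr)+\sum_{y\in\mathcal Y_i}\sigma_y\bigl(\bar A_i(\pi_1,\dots,\pi_i,y)\bigr)\Bigr)\biggr|\le2^{-cn_i}
\]
simultaneously for all $\R/\Z$-valued polynomial maps $\phi$ of degree $\le d$, all linear forms $\sigma$ that are nonzero on $\Alt$, and all linear forms $\sigma_y$ that vanish on $\Alt$.
\end{proposition}

\begin{proof}
Substitute \eqref{E:ends} into Proposition~\ref{P:expansion}(b). Only $o(n_i)$ constants occur, and each is polynomial of degree at most $2$ in $\pi_i$. Split the average according to their values, and detect those values by characters, which can be absorbed into $\phi$. At the cost of a factor $2^{o(n_i)}$, we may therefore give the constants fixed values. Let $\Xi(\pi_i)$ be the resulting value of $\psi$, extended by zero to all monic polynomials of degree $n_i$. It depends on $(f_0,g)$ only through $\boldsymbol\lambda$. So by Proposition~\ref{P:lambda} we may assume that the $\lambda_v$ with $v\in I'$ are exactly uniform and independent.

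Let $D=d+1$. Applying Cauchy--Schwarz $D$ times removes $\phi$, and bounds the average by $O(n_i)\|\Xi\|$. Here $\|\Xi\|^{2^D}$ is the mean, over all $D$-dimensional parallelepipeds, of the product of $\Xi$ over the vertices. Degenerate parallelepipeds contribute $O(q^{-n_i})$. The others contribute only if their vertices form a set $\mathcal C$ as in Proposition~\ref{P:rank}.

Choose $v,w\in I'$ such that $\sigma$ has different coefficients at $(v,w)$ and $(w,v)$. Each $\sigma_y$ has equal coefficients there. Fix $\mathcal C$ and all of $\boldsymbol\lambda$ except $\lambda_v$ and $\lambda_w$. Then $\prod_{\pi\in\mathcal C}\Xi(\pi)$ is the product of a function of $\lambda_v$, a function of $\lambda_w$, and $\psi$ of a bilinear form. Multiplication by the other $\pi_j$ is surjective on $\Lambda$, so it does not affect ranks. By Proposition~\ref{P:rank}, the contribution of $\sigma$ to the form has rank at least $cn_i$, and that of the $\sigma_y$ has rank $O(\#\mathcal Y_i)=o(n_i)$. By Cauchy--Schwarz, the mean over $\lambda_v,\lambda_w$ is at most $2^{-cn_i}$ in absolute value.

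Thus $\Exp_{\boldsymbol\lambda}\|\Xi\|^{2^D}\le2^{-cn_i}$ for every $(\pi_j)_{j\ne i}$. There are $2^{o(n_i)}$ choices of linear forms and constants. Sum over them and apply Markov's inequality.
\end{proof}

\subsection{Cubes of elliptic curves}

\begin{proposition}\label{P:singular}
Fix $(f_0,g)$ as in Proposition~\ref{P:Gowers}, and let the $\pi_i$ be uniform.
\begin{enumerate}[\upshape (a)]
\item The probability that $A$ is spread and $n_{16}(A)>m$ is at most $\epsilon+o(1)$.
\item Uniformly for $J\in\Alt$ of rank at most $2$,
\[
 \Prob(A\textup{ is $J$-singular})\le\epsilon+\Prob(n_{16}(A)>m)+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We choose random pairs of primes $(\pi_i^0,\pi_i^1)$ for $i=1,\dots,r$ in turn. Given the earlier pairs and a prime $\pi$ of degree $n_i$, consider all tuples with $\pi_j\in\{\pi_j^0,\pi_j^1\}$ for $j<i$, with $\pi_i=\pi$, and with $\pi_j$ arbitrary for $j>i$. Let $\mathcal D_i(\pi)$ record, at all these tuples,
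\begin{itemize}
\item the matrices $A_T\bmod2^\nu$ with $i\notin T$, and
\item the class of $\bar A_i$ modulo $\Alt$.
\end{itemize}
Choose $\pi_i^0$ uniformly, and choose $\pi_i^1$ uniformly among the primes with $\mathcal D_i(\pi_i^1)=\mathcal D_i(\pi_i^0)$.

For $\omega\in\{0,1\}^r$, let $\pi^\omega=(\pi_i^{\omega_i})_i$, and let $A(\omega)$ be the corresponding matrix. Each $\pi^\omega$ is exactly uniform, and exchanging $\pi_i^0$ and $\pi_i^1$ preserves the law of the cube. By construction, $A_T(\omega)\bmod2^\nu$ depends only on $(\omega_i)_{i\in T}$. In particular $\bar A_i$ depends only on $\omega_i$, and the difference $J_i$ of its two values lies in $\Alt$.

By Proposition~\ref{P:expansion}(c) and \eqref{E:scales}, the first part of $\mathcal D_i$ is a polynomial map of degree $\le d$ in $\pi$, with values in a group of order $2^{o(n_i)}$. The second part does not depend on which members of the earlier pairs are used, and it is determined by its values on $\mathcal Y_i$. So Proposition~\ref{P:Gowers} bounds every Fourier coefficient of the law of
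\[
 \bigl(\mathcal D_i(\pi),\ \bar A_i(\pi_1^0,\dots,\pi,\dots,\pi_r^0)\bigr)
\]
that is nontrivial on the copy of $\Alt$ in the last coordinate. Hence, for all but a proportion $2^{-cn_i}$ of the $(\pi_j^0)_{j\ne i}$, this law is within $2^{-cn_i}$ in total variation of its average under translation by $\Alt$.

Take $i=1$. As $A\equiv A_\emptyset+8\sum_iA_{\{i\}}\pmod{16}$, the law of $A\bmod16$ is within $o(1)$ of its average under translation by $8\Alt$. So (a) follows from Lemma~\ref{L:tight}(a).

For general $i$, we find that $J_i$ is uniform in $\Alt$ and independent of $\pi^0$ and of $\pi_1^1,\dots,\pi_{i-1}^1$, up to an error $2^{-cn_i}$. So $(J_1,\dots,J_r)$ is uniform and independent of $\pi^0$, up to an error $2^{-cn_r}$. By symmetry the same holds with any $\pi^\omega$ in place of $\pi^0$. The error is $o((\#\Alt)^{-r})$, by \eqref{E:scales}. Therefore, after conditioning on $J_1=\dots=J_r=J$, each $\pi^\omega$ is still within $o(1)$ of uniform. Every conditioned cube with $n_{16}(A(0))\le m$ satisfies the hypotheses of Proposition~\ref{P:cube}. Averaging over $\omega$ gives (b).
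\end{proof}

\subsection{Parity and conclusion}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Propositions~\ref{P:spread} and~\ref{P:singular} show that, for our shape, $A$ is $J$-singular with probability at most $2\epsilon+o(1)$, for each $J\in\Alt$ of rank at most $2$. Average over $J$ as in Lemma~\ref{L:tight}(b). It follows that $A$ has corank at least $2$ with probability at most $\frac{16}3\epsilon+o(1)$. The excluded shapes have probability at most $\epsilon$, and $\epsilon$ is arbitrary. By Theorem~\ref{T:matrix}, $\Prob(r(u)\ge2)\to0$.

F.~Trihan and S.~Yasuda \cite{TY} proved that for an abelian variety over a global function field, and any prime $l$ including the characteristic, the $l^\infty$-Selmer corank has the parity of the analytic rank. So it remains to show that the root number is equidistributed. The local root number is $-1$ at each zero of $u$, where the reduction is split multiplicative. At a simple pole it depends only on the residue field. Fix $g$. The sum of $(-1)^{\#\{\text{zeros of }u\}}$ over the possible zero divisors of $u$ is the coefficient of $X^N$ in
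\[
 \prod_{v\nmid g}\frac{1-2X^{\deg v}}{1-X^{\deg v}}=(1-X)(1-qX)\prod_{v\mid g}\frac1{1-X^{\deg v}}\prod_{v\nmid g}\frac{1-2X^{\deg v}}{(1-X^{\deg v})^2}.
\]
This function is holomorphic for $|X|<q^{-1/2}$, and has size at most $q^{o(N)}$ on $|X|=q^{-2/3}$. So the sum is at most $q^{2N/3+o(N)}$ in absolute value, whereas it has $q^{N-o(N)}$ terms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The number $r(u)$ is the sum of $\rk E_u(k)$ and the corank of $\Sha(E_u)[2^\infty]$. This gives (a) and (c). By the parity theorem, $r(u)=0$ for $100\%$ of the curves with root number $+1$, and for these curves $\Sha(E_u)[2^\infty]$ is finite. K.~Kato and Trihan \cite{KT} proved that over a global function field, finiteness of one primary part of $\Sha$ implies finiteness of $\Sha$ and the full Birch and Swinnerton-Dyer conjecture. This gives (b).
\end{proof}

\end{document}
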